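\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\cc{\mathbb C}
\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\tor{\mathbb T}
\def\la{\lambda}
\def\La{\Lambda}
\def\var{\varepsilon}
\def\mca{\mathcal A}
\def\diag{\operatorname{diag}}
\def\im{\operatorname{Im}}

\title{On density of phase-lock areas in a model of overdamped Josephson effect with two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\dot\phi=-\sin\phi+B+A_1\cos\omega_1t+A_2\cos\omega_2t$, which models an overdamped Josephson junction driven by two frequencies. With one frequency, the phase-lock areas correspond only to integer rotation numbers, and neighboring areas are separated by open sets. We show that with two frequencies the phase-lock areas are dense in the whole parameter space. No smallness assumption is made. Thus, for Baire generic parameters the mean voltage, as a function of $B$, is a devil's staircase with dense steps. The result holds for every analytic two-frequency drive whose maximum and minimum points are unique and non-degenerate. We also give an open set of parameters, described through the one-frequency phase-lock areas, where every unlocked system with irrational frequency ratio has a strange nonchaotic attractor. The same method applies to quasi-periodic Schr\"odinger operators on the line. For example, the whole spectrum of the operator $-\frac{d^2}{d\tau^2}+a(\cos\tau+\cos\alpha\tau)$ is a Cantor set for every $a>0$ outside a countable set and for Baire generic $\alpha$.
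\end{abstract}

\tableofcontents

\section{Introduction: main results, idea of proof and plan of the paper}

We study the phase-lock areas of an overdamped Josephson junction driven by two frequencies. The main result, their density (Theorem \ref{main}), is stated in Subsection 1.1. Applications to strange nonchaotic attractors and to spectra of Schr\"odinger operators are stated in Subsection 1.3.

The equation of the junction is the projectivization of a linear system. We deduce the main result from the general Theorem \ref{crit} on such systems, which is stated in Subsection 1.2 and proved in Section 3. In its proof we give complex values to the phase of the second frequency and follow the zeros of the trace of the monodromy.

\subsection{Main result: density of the phase-lock areas}

Consider the family of equations
\begin{equation}\frac{d\phi}{dt}=-\sin\phi+B+A_1\cos\omega_1t+A_2\cos(\omega_2t+x),\quad B\in\rr,\ A_j,\omega_j>0.\label{jos}\end{equation}
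For $A_2=0$ it becomes the model studied by V.M.Buchstaber and A.A.Glutsyuk in \cite{bg}. In that model the phase-lock areas exist only for integer rotation numbers \cite{bkt}. Their complement is open, and there the rotation number is an analytic submersion \cite[proposition 5.3]{bg}. We will see that a second frequency, however weak, changes this picture completely.

Set
$$\tau=\omega_1t,\quad\theta=\phi+\frac\pi2,\quad a=\frac1{\omega_1},\quad\ell=\frac B{\omega_1},\quad s_j=\frac{A_j}{\omega_1},\quad\alpha=\frac{\omega_2}{\omega_1}.$$
Then (\ref{jos}) takes the form
\begin{equation}\frac{d\theta}{d\tau}=a\cos\theta+\ell+f(\tau,\alpha\tau+x)\label{tor}\end{equation}
with $f(\tau_1,\tau_2)=s_1\cos\tau_1+s_2\cos\tau_2$. We allow $f$ to be any real-analytic function on the torus $\tor^2=\rr^2/2\pi\zz^2$. Equations (\ref{tor}) with all the phases $x$ together define a flow on $\tor^3$ with coordinates $(\theta,\tau_1,\tau_2)$.

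The {\it rotation number} is $\rho=\lim_{\tau\to+\infty}\theta(\tau)/\tau$. For irrational $\alpha$ it depends neither on the solution nor on $x$, and it is a continuous non-decreasing function of $\ell$, see \cite{herman, jm}. The product $\omega_1\rho$ is the normalized mean voltage across the junction.

\begin{definition} A parameter value is {\it phase-locked}, if the flow on $\tor^3$ has two invariant tori that are graphs of continuous maps $\theta_\pm:\tor^2\to\rr/2\pi\zz$, one of them uniformly exponentially attracting and the other one uniformly exponentially repelling. The {\it phase-lock area} $L_{j,k}$ is the set of phase-locked parameter values for which $\theta_\pm$ are homotopic to $j\tau_1+k\tau_2$.
\end{definition}

The areas $L_{j,k}$ are open. On $L_{j,k}$ one has $\rho=j+k\alpha$, that is, the mean voltage stays on the Shapiro step $j\omega_1+k\omega_2$.

\begin{theorem}\label{main} Let a real-analytic function $f$ on $\tor^2$ attain each of its maximal and minimal values at a single point, and let both points be non-degenerate. There exists an at most countable set $\mca\subset\rr_+$ such that for every $a\in\rr_+\setminus\mca$ the union of the phase-lock areas of equation (\ref{tor}) is dense in the plane $\rr^2_{\alpha,\ell}$.
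\end{theorem}

By a {\it Cantor set} we mean a non-empty closed nowhere dense subset of $\rr$ without isolated points. It may be unbounded.

\begin{corollary}\label{stair} 1) The phase-locked values form an open and dense subset in the space of all parameters $(B,A_1,A_2,\omega_1,\omega_2)$ of family (\ref{jos}).

2) For $f$ and $a$ as in Theorem \ref{main} there exists a dense $G_\delta$ set of irrational $\alpha$ for which the function $\ell\mapsto\rho$ is a devil's staircase. Namely, the points where it is not locally constant form a Cantor set, and the heights of its steps are dense in $\rr$.
\end{corollary}

\begin{proof} The function $s_1\cos\tau_1+s_2\cos\tau_2$ satisfies the conditions of the theorem for all $s_1,s_2>0$. This gives 1).

For an open interval $J$ with rational ends consider those $\alpha$ for which some $\ell\in J$ is phase-locked. They form an open dense set. Intersect these sets over all $J$ and remove the rational numbers. For $\alpha$ in the resulting $G_\delta$ set the continuous function $\rho$ is locally constant on an open dense set. It maps $\rr$ onto $\rr$, since $\rho-\ell$ is bounded. Hence the points where it is not locally constant form a Cantor set. The preimage of every open interval of values is open and non-empty, and so it contains a phase-locked point. This gives 2).
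\end{proof}

\begin{remark} Some condition on $f$ is necessary: the theorem is false for $f=s_1\cos\tau_1$. Genericity in Corollary \ref{stair} is meant in the sense of Baire. We do not prove statement 2) for almost every $\alpha$, and we do not claim that every number $j+k\alpha$ is the height of a step.
\end{remark}

\subsection{Linear systems without hyperbolic parameters}

Consider the system
\begin{equation}\frac{dY}{d\tau}=R\bigl((\ell+f(\tau,\alpha\tau+x))W+Q\bigr)Y,\qquad R=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\label{lin}\end{equation}
in one of the two following cases.

(D) {\it Dirac case:} $W=\frac12Id$, $Q=\frac12\diag(a,-a)$. For a real solution $Y=(Y_1,Y_2)$ the angle $\theta=2\arg(Y_1+iY_2)$ satisfies (\ref{tor}).

(H) {\it Hill case:} $W=\diag(0,1)$, $Q=\diag(1,0)$. Then $Y=(u',u)$, where $u''+(\ell+f)u=0$. We define $\theta$ and $\rho$ by the same formulas as above.

Let $M(x)=M(\alpha,\ell,x)\in SL_2$ be the flow matrix of system (\ref{lin}) from $\tau=0$ to $\tau=2\pi$. The flow matrix up to the time $2\pi N$ is
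$$M_N(x)=M(x+2\pi(N-1)\alpha)\cdots M(x+2\pi\alpha)M(x).$$
We call a point $(\alpha,\ell)$ {\it hyperbolic}, if there are two complementary invariant line fields, continuous in $x\in\rr/2\pi\zz$, one uniformly exponentially expanded by $M_N$ and the other one contracted. In case (D) these line fields correspond to the tori $\theta_\pm$. Thus, for real parameters, hyperbolic means phase-locked. The {\it Lyapunov exponent} is the limit of the mean value in $x$ of $\frac1N\ln\|M_N(x)\|$.

For a rational $\alpha=\frac pq$, always written in lowest terms with $q>0$, the system has period $2\pi q$. We denote the trace of its monodromy by
$$\Delta(\ell,x)=\operatorname{tr}M_q(x).$$

\begin{theorem}\label{crit} Let $f$ be an arbitrary real-analytic function on $\tor^2$. Let an open rectangle in the plane $\rr^2_{\alpha,\ell}$ contain no hyperbolic points of system (\ref{lin}). Then it contains an open rectangle $I\times J$ such that

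(i) the Lyapunov exponent vanishes for all irrational $\alpha\in I$ and all $\ell\in J$;

(ii) for every rational $\alpha\in I$ one has $|\Delta(\ell,x)|\leq2$ for all $\ell\in J$, $x\in\rr$.
\end{theorem}

Thus density of hyperbolicity reduces to a question on periodic systems: whether all their instability intervals in $J$ can be collapsed for all the phases.

\subsection{Historical remarks, applications and plan of the paper}

For one frequency, the boundaries of the phase-lock areas were described in \cite{bg} by means of the monodromy of double confluent Heun equations. For further results on their geometry see \cite{bibgl, g23, g26}.

The two-frequency equation was studied numerically by A.Bondeson, E.Ott and T.M.Antonsen \cite{boa}, who used its relation to quasi-periodic Schr\"odinger equations, and afterwards in \cite{rboag}. These papers report a devil's staircase and strange nonchaotic attractors on a Cantor set of parameters. That the steps can occur only at the heights $j+k\alpha$ is the gap labelling of R.Johnson and J.Moser \cite{jm}. The difficulty is to show that many steps are really present.

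In continuous time, the results on dense gaps known to us for analytic coefficients are perturbative. They come from KAM theory, and so concern regimes with zero Lyapunov exponent, see \cite{el, ps}. Other results give density of hyperbolicity or of mode-locking when the coefficients may be perturbed in a space of continuous functions \cite{abd, wzj}. They say nothing about a given finite-dimensional family such as (\ref{jos}).

More is known for discrete Schr\"odinger operators. J.Bellissard and B.Simon \cite{bs} proved that the almost Mathieu operator has Cantor spectrum for Baire generic coupling and frequency. Their proof uses an explicit formula for the dependence of the trace on the phase, and no such formula is available here. A.Avila and S.Jitomirskaya \cite{aj} extended the result to all non-zero couplings and irrational frequencies. M.Goldstein and W.Schlag \cite{gs} treated analytic potentials with positive Lyapunov exponent, for almost every frequency. L.Ge, S.Jitomirskaya and J.You \cite{gjy} treated an open class of analytic potentials for all irrational frequencies.

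Theorem \ref{crit} gives the following analogue of the Bellissard--Simon theorem in continuous time. It covers all energies and arbitrarily large couplings.

\begin{theorem}\label{hill} Let a real-analytic function $V$ on $\tor^2$ attain its minimal value at a single point, which is non-degenerate. For every $a>0$ outside an at most countable set there exists a dense $G_\delta$ set of irrational $\alpha$ such that the spectrum of the operator
$$-\frac{d^2}{d\tau^2}+aV(\tau,\alpha\tau+x)\quad\text{in } L^2(\rr)$$
is a Cantor set for every $x$.
\end{theorem}

Our second application shows that Theorem \ref{main} covers regimes where the unlocked dynamics is not quasi-periodic. By a {\it strange nonchaotic attractor} we mean an invariant graph of a measurable map $\tor^2\to\rr/2\pi\zz$ that exponentially attracts almost every orbit in $\tor^3$ and does not coincide almost everywhere with a continuous map.

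\begin{theorem}\label{sna} Fix $\omega_1,A_1,A_2>0$ and $B_0\in\rr$. Let the points $(B_0-A_2,A_1)$ and $(B_0+A_2,A_1)$ lie in the interiors of two different phase-lock areas of the one-frequency model with frequency $\omega_1$. There exist an open interval $U\ni B_0$ and a $\delta>0$ with the following properties.

1) For every irrational $\alpha\in(0,\delta)$ the set $K_\alpha$ of those $B\in U$ for which (\ref{jos}) is not phase-locked is uncountable. For every $B\in K_\alpha$ the flow has a strange nonchaotic attractor.

2) For a dense $G_\delta$ set of $\alpha\in(0,\delta)$ the set $K_\alpha$ is nowhere dense.
\end{theorem}

Statement 1) is a counterpart of results of A.Fedotov and F.Klopp \cite{fk} on adiabatic Schr\"odinger operators. Its proof uses the complex shift of the phase, as in \cite{herman, ss}.

Section 2 contains the necessary facts on Lyapunov exponents and periodic systems. Theorem \ref{crit} is proved in Section 3, Theorems \ref{main} and \ref{hill} in Section 4, and Theorem \ref{sna} in Section 5. Some open problems are stated at the end.

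\subsection{Idea of proof of Theorem \ref{crit}}

Replace the phase $x$ by $x+iy$. By a theorem of Avila \cite{av}, for irrational $\alpha$ the Lyapunov exponent is a convex piecewise affine function of $y$ with integer slopes. Take a point of the rectangle where the slope at $y=+0$ is minimal. Then for all nearby parameters with irrational $\alpha$ the exponent is affine, with this slope, on one and the same segment of values of $y$.

The main step is to transfer this identity to rational $\alpha$. In general, the Lyapunov exponent is discontinuous at rational $\alpha$. However, it is subharmonic in $\ell$, and this gives enough continuity for almost every real $\ell$ (Lemma \ref{key}).

If the slope is zero, we get statements (i) and (ii). If it is positive, then for every $\ell$ in an interval all the zeros of the function $\Delta(\ell,\cdot)$ in a strip are real. This is impossible. Indeed, the real curve $\Delta=0$ consists of graphs of periodic functions $\ell=\la_n(x)$, and when $\ell$ passes a maximum of $\la_n$, zeros leave the real axis.

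The idea that gaps appear when real zeros in the phase variable become complex is due to Goldstein and Schlag \cite{gs}, who realized it by a multiscale analysis. Rational frequencies, combined with analytic continuation in the coupling, were used in \cite{bs}. For the relation of Avila's theory to rational approximations see also \cite{jmarx}.

\section{Lyapunov exponents and periodic systems}

\subsection{Complex phase and complex parameter $\ell$}

The matrix $M(\alpha,\ell,z)$ is continuous in all its arguments. It is holomorphic in $\ell\in\cc$ and in $z$ from a strip $|\im z|<y_*$ determined by $f$. For $|y|<y_*$ set
$$\La(\alpha,\ell,y)=\lim_{N\to\infty}\frac1{2\pi N}\int_0^{2\pi}\ln\|M_N(x+iy)\|\,dx.$$
Thus $\La(\alpha,\ell,0)$ is the Lyapunov exponent. We say that $(\alpha,\ell)$ is {\it hyperbolic at height $y$}, if the definition from Subsection 1.2 holds, with complex lines, for the matrices $M(x+iy)$. We use two standard facts, see \cite{av}.

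(P1) The function $\La$ is non-negative, locally bounded and upper semicontinuous. It is subharmonic in $\ell$ and convex in $y$. For real $\ell$ it is even in $y$. Here semicontinuity, subharmonicity and convexity hold because the above limit is non-increasing along $N=2^k$.

(P2) Hyperbolicity at a given height persists under small changes of $\alpha$ and $M$, and the invariant line fields vary continuously. Hence $\La(\cdot,\cdot,y)$ is continuous on the open set of points hyperbolic at height $y$. This includes the points with rational $\alpha$.

\begin{theorem}[Avila \cite{av}]\label{avila} Let $\alpha$ be irrational.

1) The convex function $y\mapsto\La(\alpha,\ell,y)$ is piecewise affine with integer slopes.

2) If it is positive and affine in a neighborhood of some $y$, then $(\alpha,\ell)$ is hyperbolic at height $y$.
\end{theorem}

\begin{proposition}\label{nonreal} Every point $(\alpha,\ell)$ with $\im\ell\neq0$ is hyperbolic at height $0$.
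\end{proposition}

\begin{proof} Let $\im\ell>0$; the other case is symmetric. For real $x$ every solution of (\ref{lin}) satisfies
$$\frac d{d\tau}\bigl(iY^*RY\bigr)=2\im\ell\cdot Y^*WY.$$
For $Y\not\equiv0$ the integral of the right-hand side over $[0,2\pi]$ is positive, both in case (D) and in case (H). Therefore each matrix $M(x)$ sends the closed disk $\{iY^*RY\geq0\}\subset\mathbb{CP}^1$ to its interior. This is the cone criterion for hyperbolicity.
\end{proof}

\begin{lemma}\label{key} Let $\alpha_m\to\alpha$, where $\alpha$ may be rational. Then
$$\limsup_{m\to\infty}\La(\alpha_m,\ell,0)=\La(\alpha,\ell,0)\quad\text{for almost every }\ell\in\rr.$$
\end{lemma}

\begin{proof} The functions $u_m(\ell)=\La(\alpha_m,\ell,0)$ are subharmonic on $\cc$ and locally uniformly bounded. Set $v=\limsup u_m$. By the Brelot--Cartan theorem \cite[section 3.4]{ran}, the upper semicontinuous regularization $v^*$ is subharmonic, and $v=v^*$ outside a polar set.

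On $\cc\setminus\rr$ one has $v=\La(\alpha,\cdot,0)$, by Proposition \ref{nonreal} and (P2). Thus the subharmonic functions $v^*$ and $\La(\alpha,\cdot,0)$ coincide almost everywhere in the plane, and hence everywhere. A polar subset of $\rr$ has zero length. This proves the lemma.
\end{proof}

\subsection{Rational frequencies: bands and gaps}

Let $\alpha=\frac pq$. For $w\in\cc$ let $g(w)$ be the logarithm of the largest modulus of a root of the polynomial $\mu^2-w\mu+1$. The function $g$ is continuous, subharmonic and non-negative. It vanishes exactly on $[-2,2]$ and is harmonic elsewhere. One has
\begin{equation}\La\Bigl(\frac pq,\ell,y\Bigr)=\frac1{2\pi q}\int_0^{2\pi}g(\Delta(\ell,x+iy))\,dx.\label{rat}\end{equation}
In particular, for a fixed rational $\alpha$ the function $\La$ is continuous in $(\ell,y)$. The point $(\frac pq,\ell)$ is hyperbolic at height $y$ exactly when $\Delta(\ell,\cdot)$ omits $[-2,2]$ on the line $\im z=y$.

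For rational $\alpha$ the rotation number $\rho(\ell,x)$ depends on $x$. It is continuous in all the parameters and non-decreasing in $\ell$. Let us recall the Floquet theory of Dirac and Hill systems, with a fixed real $x$, see \cite{bes}. The function $\Delta(\cdot,x)$ takes values in $[-2,2]$ only at real points.

The {\it $n$-th band} is the closure of the interval $\{\frac nq<\rho<\frac{n+1}q\}$. Inside a band one has $\Delta=2\cos(\pi q\rho)$ and $\partial_\ell\Delta\neq0$. Thus the band contains one zero of $\Delta(\cdot,x)$. We denote it by $\la_n(x)$. It is the unique solution of the equation $\rho(\ell,x)=(n+\frac12)/q$.

The {\it $n$-th gap} is the segment $\{\rho=\frac nq\}$. In its interior $|\Delta|>2$. Its ends are the only zeros of $\Delta-2(-1)^n$ in it, and their total multiplicity is two. The gap is {\it collapsed} if it is a point. In case (H) one has $n\geq0$, and the gap number zero is a half-line, which we do not consider.

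\begin{proposition}\label{small} For every $T>0$ there exists a $C>0$ such that for every $\alpha=\frac pq\in[-T,T]$ the following statements hold.

1) For every real $x$ each band meets $[-T,T]$ in a set of length at most $C/q$.

2) Each function $\la_n(x)$ is real-analytic and periodic, and its oscillation is at most $C/q$.
\end{proposition}

\begin{proof} The function $\gamma(\ell)=g(\Delta(\ell,x))/q$ is positive and harmonic for $\im\ell>0$. By Proposition \ref{nonreal} and compactness, $\gamma(i)$ is bounded from below by a positive constant independent of $\alpha\in[-T,T]$ and of $x$. Harnack's inequality in the half-plane gives
$$\gamma(\ell+i\eta)\geq c\eta\quad\text{for }\ell\in[-T,T],\ 0<\eta\leq1,$$
with $c=c(T)>0$. For $\ell$ inside a band $\gamma(\ell+i\eta)=\pi\eta\,\partial_\ell\rho+o(\eta)$. Hence $\partial_\ell\rho\geq c/\pi$ there. The increment of $\rho$ over a band is $1/q$, and 1) follows.

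The function $\la_n$ is analytic by the Implicit Function Theorem. The shift of time by $2\pi$ shows that $\rho(\ell,x+2\pi\alpha)=\rho(\ell,x)$. Therefore $\rho$ and $\la_n$ have period $2\pi/q$ in $x$. Set $C_f=\max|\partial f/\partial\tau_2|$. Since $W\geq0$, the right-hand side of the equation for $\theta$ is non-decreasing in $\ell+f$. The comparison theorem gives
$$\rho(\ell+C_f|x-x'|,x')\geq\rho(\ell,x).$$
Hence $|\la_n(x)-\la_n(x')|\leq C_f|x-x'|$. Together with periodicity, this yields 2).
\end{proof}

\section{Proof of Theorem \ref{crit}}

Let $\Pi$ be an open rectangle without hyperbolic points. For $(\alpha,\ell)\in\Pi$ with irrational $\alpha$ let $\kappa(\alpha,\ell)$ be the right derivative of $\La(\alpha,\ell,y)$ at $y=0$. It is a non-negative integer, by Theorem \ref{avila} and (P1). Let $\kappa$ be its minimal value, attained at a point $(\alpha_0,\ell_0)\in\Pi$. Choose a $y_0\in(0,y_*)$ such that
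\begin{equation}\La(\alpha_0,\ell_0,y)=\La(\alpha_0,\ell_0,0)+\kappa y\quad\text{for }0\leq y\leq y_0.\label{aff0}\end{equation}
We show that for $\kappa=0$ the statements of the theorem hold, and that the case $\kappa\geq1$ is impossible.

\subsection{Case of zero slope}

Note that at the points of $\Pi$ with irrational $\alpha$
\begin{equation}\kappa(\alpha,\ell)=0\quad\text{implies}\quad\La(\alpha,\ell,0)=0.\label{impl}\end{equation}
Indeed, in this case the even function $\La(\alpha,\ell,\cdot)$ is constant near $y=0$. If it were positive, the point would be hyperbolic by Theorem \ref{avila}.

Let $\kappa=0$. Then $\La(\alpha_0,\ell_0,y_0)=0$, by (\ref{aff0}) and (\ref{impl}). By upper semicontinuity, $\La(\alpha,\ell,y_0)<y_0$ on an open rectangle $I\times J\subset\Pi$. For irrational $\alpha\in I$ and $\ell\in J$ convexity gives
$$\kappa(\alpha,\ell)\leq\frac{\La(\alpha,\ell,y_0)-\La(\alpha,\ell,0)}{y_0}<1.$$
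Hence $\kappa(\alpha,\ell)=0$, and (\ref{impl}) yields statement (i).

Now let $\alpha\in I$ be rational. Approximate it by irrational numbers and apply Lemma \ref{key}. We get $\La(\alpha,\ell,0)=0$ for almost every $\ell\in J$. By (\ref{rat}) and continuity, $g(\Delta(\ell,x))=0$ for all $\ell\in J$ and $x\in\rr$. This is statement (ii).

\subsection{Case of positive slope: all the zeros of the trace are real}

\begin{lemma}\label{real} Let $\kappa\geq1$. There exist an open rectangle $I\times J\subset\Pi$ and a $y_2>0$ such that for every rational $\alpha\in I$ and every $\ell\in J$ one has
$$\Delta(\ell,z)\neq0\quad\text{whenever }0<|\im z|<y_2.$$
\end{lemma}

\begin{proof} Set $y_j=jy_0/4$, $j=1,2,3$. The point $(\alpha_0,\ell_0)$ is hyperbolic at these three heights, by (\ref{aff0}) and Theorem \ref{avila}. By (P2), there is an open rectangle $I\times J\subset\Pi$ all of whose points are hyperbolic at the same heights and satisfy
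$$\La(\alpha,\ell,y_3)-\La(\alpha,\ell,y_2)<(\kappa+1)(y_3-y_2).$$

{\bf Step 1: irrational $\alpha\in I$.} By this inequality and convexity, the right slope of $\La(\alpha,\ell,\cdot)$ at $y_2$ is less than $\kappa+1$. Being an integer, it is at most $\kappa$. The right slope at $0$ is at least $\kappa$, by minimality. Therefore
\begin{equation}\La(\alpha,\ell,y)=\La(\alpha,\ell,0)+\kappa y\quad\text{for }0\leq y\leq y_2,\ \ell\in J.\label{aff}\end{equation}

{\bf Step 2: identity (\ref{aff}) holds for rational $\alpha\in I$ as well.} Take irrational numbers $\alpha_m\in I$ tending to $\alpha$. For $\ell\in J$ and $j=1,2$, by Step 1 and (P2),
$$\La(\alpha_m,\ell,0)=\La(\alpha_m,\ell,y_j)-\kappa y_j\longrightarrow\La(\alpha,\ell,y_j)-\kappa y_j.$$
By Lemma \ref{key}, this limit equals $\La(\alpha,\ell,0)$ for almost every $\ell\in J$. Both expressions are continuous in $\ell$, by (\ref{rat}), so they coincide on all of $J$. Thus (\ref{aff}) holds at the three points $y=0,y_1,y_2$. By convexity, it holds on $[0,y_2]$.

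{\bf Step 3: absence of zeros.} Fix a rational $\alpha\in I$ and an $\ell\in J$. The function $u(z)=g(\Delta(\ell,z))$ is non-negative and subharmonic on the annulus
$$\{0<\im z<y_2\}/2\pi\zz.$$
Its mean value over the circle $\im z=y$ equals $q\La(\alpha,\ell,y)$, and hence is affine in $y$. The second derivative of this mean value is, up to a positive factor, the projection to the $y$-axis of the non-negative measure $(\partial_x^2+\partial_y^2)u$. Therefore this measure vanishes, and $u$ is harmonic on the annulus.

The mean value is positive, since $\kappa\geq1$. By the minimum principle, $u>0$ on the annulus. In particular, $\Delta(\ell,z)\neq0$ there. The lower strip is treated by complex conjugation. The lemma is proved.
\end{proof}

\subsection{End of proof: zeros have to leave the real axis}

Let $\kappa\geq1$, and let $I\times J$ be the rectangle from Lemma \ref{real}. We may assume that it lies in $[-T,T]^2$ for some $T$. Take an $\alpha=\frac pq\in I$ with $q$ so large that the length of $J$ exceeds $4C/q$, where $C$ is the constant from Proposition \ref{small}.

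Let $\ell_c$ be the center of $J$. The point $(\alpha,\ell_c)$ is not hyperbolic. Hence $|\Delta(\ell_c,x_c)|\leq2$ for some real $x_c$. This means that for the phase $x_c$ the point $\ell_c$ lies in a band, say the $n$-th one. By Proposition \ref{small}, all the values of the periodic function $\la_n$ lie within the distance $2C/q$ from $\ell_c$. Thus they lie in $J$.

Let $\ell_*=\la_n(x_*)$ be the maximal value of $\la_n$. Extend $\la_n$ holomorphically to a disk $D$ centered at $x_*$ of radius less than $y_2$. Then
$$\Delta(\la_n(z),z)=0\quad\text{for }z\in D.$$
The function $\la_n$ is not constant: otherwise $\Delta(\ell_*,\cdot)\equiv0$, contrary to Lemma \ref{real}. Hence $\la_n(D)$ is a neighborhood of $\ell_*$. So there exists a $z\in D$ for which $\ell=\la_n(z)$ is real, lies in $J$ and is greater than $\ell_*$.

This $z$ is not real, because $\ell_*$ is the maximum of $\la_n$ on $\rr$. But $\Delta(\ell,z)=0$, which contradicts Lemma \ref{real}. Therefore $\kappa=0$. Theorem \ref{crit} is proved. \hfill$\Box$

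\section{Application: density of phase-lock areas and Cantor spectrum}

It remains to exclude statement (ii) of Theorem \ref{crit}. Throughout this section we are in one of two situations. Either we are in case (D) with $f$ as in Theorem \ref{main}, or we are in case (H) with $f=-aV$ and $V$ as in Theorem \ref{hill}. In both situations the system depends analytically on $a>0$.

\subsection{No gap is identically collapsed}

We use the classical harmonic approximation, see \cite{har, sim}. Let $v$ be a smooth periodic function having, on a period, a single point $\tau_0$ of global minimum, with $v''(\tau_0)=2b^2$, $b>0$. Then for every fixed $m\geq0$ both ends of the $m$-th band of the equation $-h^2u''+vu=\var u$ have the form
\begin{equation}\var=\min v+(2m+1)bh+o(h),\quad\text{as }h\to0.\label{harm}\end{equation}

\begin{lemma}\label{open} Let $\alpha=\frac pq$. Let $n\in\zz$ in case (D), and $n\geq1$ in case (H). The squared length $\Gamma_{\alpha,n}(a,x)$ of the $n$-th gap is a real-analytic function on $\rr_+\times\rr$, and it does not vanish identically.
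\end{lemma}

\begin{proof} The ends of the gap are the two zeros of the function $\Delta-2(-1)^n$ in a small complex neighborhood of the gap. By the residue formula, their symmetric polynomials are analytic in $(a,x)$. Hence so is their squared difference. It remains to find one pair $(a,x)$ for which the gap is not collapsed.

The closed curve $\tau\mapsto(\tau,\alpha\tau+x)$, $\tau\in\rr/2\pi q\zz$, is embedded in $\tor^2$. By a choice of $x$ we can make it pass through any given point.

{\bf Case (H).} Let the curve pass through the minimum point of $V$, and let $v$ be the restriction of $V$ to it. Formula (\ref{harm}) with $h^2=1/a$, $\var=\ell/a$ shows that the $n$-th gap is not collapsed for large $a$.

{\bf Case (D), $n\geq1$.} Let the curve pass through the maximum point of $f$, and let $v$ be the restriction of $-f$ to it. Set
$$h^2=\frac2a,\qquad\var=\min v+2nbh,\qquad\ell=a+\var.$$
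System (\ref{lin}) reads $Y_1'=-\frac12(\var-v)Y_2$, $Y_2'=\frac12(2a+\var-v)Y_1$. For large $a$ it is equivalent to the equation
$$-(PY_2')'+vY_2=\var Y_2,\qquad P=\frac4{2a+\var-v}=h^2(1+O(h^2)).$$
Consider the operator $u\mapsto-(Pu')'+vu$ with this fixed coefficient $P$. The ends of its bands are its periodic and antiperiodic eigenvalues. By the min-max principle, they lie between the corresponding eigenvalues of the operators
$$u\mapsto-h^2(1\pm C'h^2)u''+vu$$
with a constant $C'$. Hence they satisfy (\ref{harm}) too.

Thus for large $a$ the number $\var$ lies strictly between the bands with numbers $n-1$ and $n$. So the monodromy is hyperbolic, and $Y_2$ has on average $n$ zeros per period. These zeros are the passages of $\theta$ through $2\pi\zz$. All of them occur in the positive direction, since there $\theta'=2a+\var-v>0$. Hence $\rho=n/q$, and $\ell$ is an interior point of the $n$-th gap.

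{\bf Case (D), $n\leq0$.} The change $(\theta,\ell,f)\mapsto(\pi-\theta,-\ell,-f)$ preserves the form of equation (\ref{tor}) and changes the sign of $\rho$. It reduces the case $n\leq-1$ to the previous one. Finally, if $|\ell|<a-\max|f|$, then the segment $0\leq\theta\leq\pi$ is forward invariant, and so $\rho=0$. Hence the gap number zero is not collapsed for large $a$. The lemma is proved.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{hill}}

Let $\mca$ be the set of those $a>0$ for which $\Gamma_{\alpha,n}(a,\cdot)\equiv0$ for some rational $\alpha$ and some $n$ as in Lemma \ref{open}. For each pair $(\alpha,n)$ these values of $a$ form a discrete subset of $\rr_+$, by the lemma. Hence $\mca$ is at most countable.

Let $a\notin\mca$. Suppose that the hyperbolic points are not dense in the plane. Then statement (ii) of Theorem \ref{crit} holds on some bounded open rectangle $I\times J$. Take an $\alpha=\frac pq\in I$ with large $q$.

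For every $x$ the interval $J$ is covered by bands. By Proposition \ref{small}, it does not lie in a single band. Hence for $x=0$ it contains a collapsed gap, say the $n$-th one. The ends of this gap are continuous in $x$, so it stays inside $J$ for $x$ close to $0$. By (ii), it remains collapsed for these $x$. Therefore $\Gamma_{\alpha,n}(a,\cdot)\equiv0$, by analyticity. This contradicts the choice of $a$.

Thus the hyperbolic points are dense. In case (D) this is Theorem \ref{main}.

In case (H) we argue as in Corollary \ref{stair} and get a dense $G_\delta$ set of irrational $\alpha$ for which the hyperbolic values of $\ell$ are dense in $\rr$. For irrational $\alpha$ and every $x$ the spectrum coincides with the set of non-hyperbolic $\ell$ \cite{john}. It also coincides with the set where the continuous function $\rho$ is not locally constant \cite{jm}. Hence it is nowhere dense and has no isolated points. Theorem \ref{hill} is proved. \hfill$\Box$

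\section{Application: strange nonchaotic attractors}

\subsection{Proof of Theorem \ref{sna}}

Let $\Delta^0(\ell)$ and $\rho^0(\ell)$ be the trace of the monodromy and the rotation number of the one-frequency system, with $f=s_1\cos\tau_1$. For $\alpha=0$ the two-frequency system has
$$\Delta(\ell,z)=\Delta^0(\ell+s_2\cos z).$$
Set $\ell_0=B_0/\omega_1$. By assumption, the points $\ell_0\pm s_2$ are interior points of two different gaps of the one-frequency system. Choose a bounded open interval $J\ni\ell_0$ and a $y_0>0$ such that the points $\ell\pm s_2\cosh y$ stay in the interiors of these gaps for $\ell\in\overline J$, $0\leq y\leq y_0$. We take $U=\omega_1J$.

{\bf Step 1: the Lyapunov exponent is positive on $J$ for all small $\alpha$.} Let $\ell\in\overline J$ and $0<y\leq y_0$. The number $\ell+s_2\cos(x+iy)$ is either non-real or equal to $\ell\pm s_2\cosh y$. In both cases $\Delta(\ell,x+iy)\notin[-2,2]$. Hence $(0,\ell)$ is hyperbolic at height $y$.

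By (\ref{rat}), the function $\La(0,\ell,y)$ is continuous, and it is positive for $y=0$, $\ell\in\overline J$. So we can fix a $y\in(0,y_0/2)$ for which
$$2\La(0,\ell,y)-\La(0,\ell,2y)>0\quad\text{on }\overline J.$$
By (P2) and compactness, this inequality persists for $|\alpha|<\delta$, with some $\delta>0$. Convexity in $y$ then gives
$$\La(\alpha,\ell,0)\geq2\La(\alpha,\ell,y)-\La(\alpha,\ell,2y)>0\quad\text{for }|\alpha|<\delta,\ \ell\in\overline J.$$

{\bf Step 2: the set $K_\alpha$ is uncountable.} Let $\bar\rho(\alpha,\ell)$ be the mean value in $x$ of the rotation number. For irrational $\alpha$ it is just $\rho$. The increments of any two solutions of (\ref{tor}) over the same time interval differ by less than $2\pi$. Hence $\bar\rho$ differs by at most $1/N$ from the mean value in $x$ of $\theta(2\pi N)/2\pi N$, where $\theta(0)=0$. Therefore $\bar\rho$ is continuous in $(\alpha,\ell)$.

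One has
$$\bar\rho(0,\ell)=\frac1{2\pi}\int_0^{2\pi}\rho^0(\ell+s_2\cos x)\,dx.$$
This function is not constant on $J$, because $\rho^0$ is continuous and non-decreasing and $\rho^0(\ell_0-s_2)<\rho^0(\ell_0+s_2)$. Decreasing $\delta$, we get that for every irrational $\alpha\in(0,\delta)$ the values of $\rho$ on $J$ fill a non-degenerate interval. At the phase-locked points $\rho$ takes only countably many values. Hence $K_\alpha$ is uncountable.

{\bf Step 3: the attractor} (cf. \cite{herman}). Let $\alpha\in(0,\delta)$ be irrational and $B\in K_\alpha$. By Step 1 and Oseledets' theorem, there exist measurable invariant unstable and stable line fields. They define two invariant graphs over $\tor^2$. For almost every phase, all the orbits outside the second graph are exponentially attracted to the first one.

Suppose that the first graph coincides almost everywhere with a continuous one. We then have a continuous invariant line field on which the logarithm of the expansion factor has positive mean value. The rotation $x\mapsto x+2\pi\alpha$ is uniquely ergodic. Hence $\|M_N(x)\|$ grows exponentially, uniformly in $x$. This implies hyperbolicity \cite{yoc}, contrary to the choice of $B$. Statement 1) is proved.

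{\bf Step 4: statement 2).} By Step 1, statement (i) of Theorem \ref{crit} fails on every rectangle in $(0,\delta)\times J$. Hence the hyperbolic points are dense there; note that no value of $a$ has to be excluded. The Baire argument from Corollary \ref{stair} finishes the proof. \hfill$\Box$

\subsection{Open problems}

\begin{problem} Is the exceptional set $\mca$ empty for the drive $s_1\cos\tau_1+s_2\cos\tau_2$? Does statement 2) of Corollary \ref{stair} hold for almost every, or for every irrational $\alpha$?
\end{problem}

\begin{problem} Describe the geometry of an individual area $L_{j,k}$. For which parameters does the step of height $j\omega_1+k\omega_2$ collapse? For one frequency this is the question on adjacencies studied in \cite{bg, bibgl}.
\end{problem}

\begin{problem} Are the phase-lock areas dense for a drive with three frequencies? Our proof uses Theorem \ref{avila}, which is specific to a one-dimensional phase $x$.
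\end{problem}

\end{document}
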